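\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Square Period Doubling Hamiltonian]{Absolutely Continuous Spectrum for the Square Period Doubling Hamiltonian at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider discrete Schr\"odinger operators on $\Z^2$ whose potential is the sum of two period doubling sequences, one in each coordinate. The period doubling sequence is the basic example of a pattern Sturmian Toeplitz sequence, and on the line it produces purely singular continuous spectrum of zero measure. We prove that in the plane the spectrum is almost surely purely absolutely continuous, for every choice of the two coupling constants. The same holds in all higher dimensions. The main step shows that, after $k$ renormalizations, the effective coupling at a typical energy is at most of order $1/k$, up to logarithms, however large the original coupling is.
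\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

A theorem of Kotani \cite{K89} says that an ergodic Schr\"odinger operator
\begin{equation}\label{e.oper}
[H_V \psi](j) = \psi(j+1) + \psi(j-1) + V(j) \psi(j)
\end{equation}
in $\ell^2(\Z)$ almost surely has no absolutely continuous spectrum if its potential is aperiodic and takes finitely many values. The usual one-dimensional models of quasicrystals are of this kind, and for the most ordered ones much more is known. Recall that a recurrent aperiodic sequence is pattern Sturmian if its maximal pattern complexity is as small as possible. Apart from codings of rotations, all such sequences belong to Toeplitz subshifts \cite{LPS25}. For the latter, Damanik, Liu, and Qu proved the following result \cite{DLQ15}.

\begin{theorem}\label{t.line}
If $V$ is a pattern Sturmian Toeplitz sequence, then $H_V$ has purely singular continuous spectrum, and this spectrum is a Lebesgue null set.
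\end{theorem}

The prototype is the period doubling subshift $\Omega$, generated by the substitution $a \mapsto ab$, $b \mapsto aa$, where $a \neq b$ are real numbers. It is strictly ergodic, and $|a-b|$ plays the role of the coupling constant. In this case Theorem~\ref{t.line} goes back to \cite{BBG91, D01}.

Physical quasicrystals are two- or three-dimensional. One would like to know whether singular spectrum is a consequence of aperiodic order or only of dimension one. The standard test case is a separable operator,
\begin{equation}\label{e.square}
[H_{V, \tilde V} \psi](j) = \sum_{|j' - j| = 1} \psi(j') + \big( V(j_1) + \tilde V(j_2) \big) \psi(j), \qquad j = (j_1,j_2) \in \Z^2;
\end{equation}
compare the survey \cite{DEG15}. We determine its almost sure spectral type for period doubling potentials.

\begin{theorem}\label{t.main}
Let $\Omega$ and $\tilde \Omega$ be the period doubling subshifts over arbitrary pairs of real numbers $a \neq b$ and $\tilde a \neq \tilde b$. For almost every $(V, \tilde V) \in \Omega \times \tilde \Omega$, with respect to the product of the invariant measures, $H_{V,\tilde V}$ has purely absolutely continuous spectrum.
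\end{theorem}

The potential in Theorem~\ref{t.main} takes at most four values and has no nonzero period. We know of no earlier proof of absolutely continuous spectrum for an ergodic potential on $\Z^2$ with these two properties. The theorem needs no smallness assumption and excludes no coupling constants.

\begin{coro}\label{c.main}
{\rm (a)} The density of states measure of the family $H_{V,\tilde V}$ is absolutely continuous. Every open interval that meets the spectrum meets it in a set of positive Lebesgue measure.

{\rm (b)} For every $d \ge 2$, the operator in $\ell^2(\Z^d)$ with potential $V_1(j_1) + \dots + V_d(j_d)$, where the $V_i$ are chosen independently from period doubling subshifts, almost surely has purely absolutely continuous spectrum.
\end{coro}

Section~\ref{s.separable} reviews earlier work on separable models and describes our method. Section~\ref{s.pd} contains the one-dimensional estimates, and Section~\ref{s.plane} derives Theorem~\ref{t.main} from them.

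\section{Separable Quasicrystal Potentials}\label{s.separable}

The operator \eqref{e.square} equals $H_V \otimes I + I \otimes H_{\tilde V}$. Its spectrum is therefore the sum of the two one-dimensional spectra, and its spectral measures are convolutions. The question is when a convolution of two singular spectral measures is absolutely continuous. Most of the literature, including the numerical work \cite{EL08}, concerns Fibonacci potentials.

\begin{theorem}\label{t.fib}
Let $V$ and $\tilde V$ be Fibonacci potentials. Then the following hold for $H_{V,\tilde V}$:
\begin{itemize}
\item if the coupling constants are equal and large, the spectrum has zero Lebesgue measure;
\item if they are equal and small, the spectrum is an interval;
\item for Lebesgue almost every pair of small coupling constants, the density of states measure is absolutely continuous.
\end{itemize}
\end{theorem}

The first statement follows from \cite{DEGT08}, the second is from \cite{DG11}, and the third is due to Damanik, Gorodetski, and Solomyak \cite{DGS15}. The third is the closest predecessor of Theorem~\ref{t.main}. It concerns the phase average of the spectral measures, whose absolute continuity does not determine the spectral type. Bellissard and Schulz-Baldes \cite{BS00} obtained absolutely continuous spectrum from sums of three suitably constructed Jacobi matrices with singular spectrum.

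There have been indications that substitutions of constant length behave differently from the Fibonacci substitution at large coupling. Liu, Qu, and Yao \cite{LQY22} gave a symbolic description of the period doubling spectrum and bounded its Hausdorff dimension from below independently of the coupling. They also found unbounded trace orbits, which we will have to control. Liu and Lv \cite{LL26} recently showed that the Thue--Morse spectrum has dimension one. Large dimension alone, however, does not make a convolution absolutely continuous.

Our starting point is the trace map of \cite{BBG91}. Eliminating all but one site in $2^k$ turns the eigenvalue equation into an equation of the same form, with a renormalized coupling $D_k(E)$. We show that the proportion of bands on which $|D_k| \ge 1/t$ is $O(t \log k/k)$. The proof has two parts. The Thouless formula, applied to a rank one perturbation in each period, gives the bound on average over $k$. A monotonicity property in the coupling constant then converts the average bound into a bound for each $k$.

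It follows that the spectral measures of consecutive periodic approximants differ by about $1/k$ in total variation. These differences cannot be summable, by Theorem~\ref{t.line}. In a convolution, however, the differences belonging to the same scale are multiplied, and $1/k^2$ is summable. This last step is a version of the familiar Littlewood--Paley estimate for convolutions.

The monotonicity argument uses that the trace map is the same at every step. We do not treat general Toeplitz codings, and we make no claim about exceptional phases.

\section{Period Doubling Approximants}\label{s.pd}

We use the Toeplitz description of $\Omega$; see, for example, \cite{BG13}. Let $a_k = a$ for even $k$ and $a_k = b$ for odd $k$. For a $2$-adic integer $r$, put
$$
\Gamma_k = \{ j \in \Z : j \equiv r \bmod 2^k \}, \qquad V_r(j) = a_k \quad \text{for } j \in \Gamma_k \setminus \Gamma_{k+1}.
$$
If $r \notin \Z$, then $V_r \in \Omega$, and $r \mapsto V_r$ carries Haar measure to the invariant measure. We write $\EE$ for the Haar average.

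Let $V_{r,k}$ be the $2^k$-periodic potential that equals $V_r$ off $\Gamma_k$ and $a_k$ on $\Gamma_k$. The spectral measure of $\delta_0$ for this potential has a density $F_k = F_{r,k}$. For $F \in L^1(\R)$, set
$$
\osc(F,h) = \sup_{|s| \le h} \| F(\cdot + s) - F \|_1 .
$$
The goal of this section is the following pair of estimates.

\begin{prop}\label{p.approx}
There are $C, \delta > 0$ such that for all $k \ge 2$,
\begin{align}
\EE \, \| F_k - F_{k-1} \|_1 & \le C (\log k)^4 / k, \label{e.tv} \\
\EE \, \osc (F_k, k^3 2^{-k}) & \le C k^{-\delta}. \label{e.osc}
\end{align}
\end{prop}

Adding a constant to the potential translates $F_k$, and changing the sign of the potential reflects $F_k$. We may therefore assume that $a = 0$ and $b = -\lambda$ with $\lambda > 0$. Up to the end of Subsection~\ref{ss.edges}, the constants $c$, $C$, $C_0$ do not depend on $\lambda$.

\subsection{Decimation and the Trace Map}

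Define polynomials in $E$ by
\begin{equation}\label{e.trace}
X_0 = E, \quad Y_0 = E + \lambda, \qquad X_{k+1} = X_k Y_k - 2, \quad Y_{k+1} = X_k^2 - 2 .
\end{equation}
Put $\Pi_k = X_0 \cdots X_{k-1}$ and $D_k = Y_k - X_k$. Then
$$
D_{k+1} = - X_k D_k, \qquad D_k = (-1)^k \lambda \Pi_k = (a_k - a_{k+1}) \Pi_k .
$$

We use the following facts about a potential of period $q$ with discriminant $X$; see \cite[Chapter~7]{T00}. The set $\{ |X| < 2 \}$ consists of $q$ open intervals, the bands, and $X$ maps each of them bijectively onto $(-2,2)$. The spectral density of $\delta_0$ vanishes off the bands, and on them it equals
\begin{equation}\label{e.floquet}
\frac{|\psi(0)|^2}{\pi |W(\psi, \bar \psi)|} = \frac{|p(E)|}{\pi \sqrt{4 - X(E)^2}} .
\end{equation}
Here $\psi$ is a Floquet solution, $W$ is the Wronskian, and $p$ is a polynomial of degree less than $q$. The density of states measure $\nu$ gives each band mass $1/q$, and on each band $\arccos (X/2)$ is uniformly distributed. The Thouless formula reads
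\begin{equation}\label{e.thouless}
\int \log |E - z| \, d\nu(E) = \frac1q \operatorname{arccosh} \max \Big( 1, \frac{|X(z)|}{2} \Big), \qquad z \in \R .
\end{equation}

\begin{lemma}\label{l.decim}
The discriminant of $V_{r,k}$ is $X_k$. If $\Pi_k(E) \neq 0$, there is a real vector $(\alpha_k, \beta_k) \neq 0$, depending on $r$ and $E$, such that
\begin{equation}\label{e.density}
F_k = \frac{|\Pi_k| (\alpha_k^2 + \beta_k^2 + \alpha_k \beta_k X_k)}{\pi \sqrt{4 - X_k^2}} \qquad \text{if } |X_k| < 2 .
\end{equation}
For $k \ge 1$, the same formula with $Y_k$ in place of $X_k$ gives $F_{k-1}$. The numbers $Q_k = |\Pi_k| (\alpha_k^2 + \beta_k^2)$ satisfy
\begin{equation}\label{e.Q}
Q_0 = 1, \qquad Q_{k+1} \le \big( |X_k| + 4 + 4 |X_k|^{-1} \big) Q_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ agree with $V_r$ off $\Gamma_k$, and let $\psi$ solve $H_V \psi = E \psi$. List $\Gamma_k$ in increasing order as $(j_m)_{m \in \Z}$ with $j_0 \le 0 < j_1$, and put $\phi(m) = \psi(j_m)$. We claim that $\psi \mapsto \phi$ is a bijection onto the solutions of
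$$
\phi(m+1) + \phi(m-1) = Z_m \phi(m), \qquad Z_m = X_k + (a_k - V(j_m)) \Pi_k ,
$$
and that it multiplies Wronskians by $\Pi_k$.

This is clear for $k = 0$. In passing to $k+1$, we eliminate every second site. At those sites $Z_m = X_k$, so that $\phi(m) = (\phi(m-1) + \phi(m+1))/X_k$. Wronskians are multiplied by $X_k$, and the coefficient at a remaining site becomes
$$
X_k Z_m - 2 = Y_{k+1} + (a_k - V(j_m)) \Pi_{k+1} = X_{k+1} + (a_{k+1} - V(j_m)) \Pi_{k+1} .
$$
This proves the claim.

For $V_{r,k}$ we have $Z_m \equiv X_k$, which identifies the discriminant. For $V_{r,k-1}$ we have $Z_m \equiv Y_k$. Write $\psi(0) = \alpha_k \phi(0) + \beta_k \phi(1)$. Then $(\alpha_0,\beta_0) = (1,0)$, and $(\alpha_{k+1}, \beta_{k+1})$ is either $(\alpha_k + \beta_k/X_k, \beta_k/X_k)$ or $(\alpha_k/X_k, \beta_k + \alpha_k/X_k)$. These vectors are nonzero and do not depend on the values of $V$ on $\Gamma_k$, and \eqref{e.Q} follows. Finally, take $\phi(m) = e^{\mathrm{i} m \theta}$ with $2 \cos \theta = X_k$, respectively $Y_k$, and use \eqref{e.floquet}.
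\end{proof}

Let $\nu_k$ be the density of states measure of $V_{r,k}$, and let $\gamma_k(z)$ be the corresponding quantity \eqref{e.thouless}. Note that $d\nu_k = \EE F_k \, dE$.

\subsection{Cells and Signs}

Introduce the rational functions
$$
P_k = \frac{X_k + 2}{D_k}, \qquad M_k = \frac{X_k - 2}{D_k}, \qquad U_k = \frac{X_k}{D_k} = \frac{P_k + M_k}{2} .
$$
In these variables \eqref{e.trace} becomes
\begin{equation}\label{e.means}
P_{k+1} = - U_k - 1, \qquad M_{k+1} = - \frac{2 P_k M_k}{P_k + M_k} - 1 .
\end{equation}
We call the components of $\{ E \in \R : \Pi_k(E) \neq 0 \}$ the \emph{cells} of level $k$.

\begin{lemma}\label{l.cells}
There are $2^k$ cells of level $k$, and on each of them $(-1)^k U_k$ increases from $-\infty$ to $\infty$. Each cell contains exactly one band of $X_k$ and exactly one zero $e$ of $X_k$, called its center. For $E$ in this cell,
\begin{equation}\label{e.cone}
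\Big| \frac{1}{D_k(E)} - \frac{1}{D_k(e)} \Big| \le \frac{|U_k(E)|}{2} .
\end{equation}
The signs of $X_0, \dots, X_{k-1}$ label the cells bijectively by $\{+,-\}^k$.
\end{lemma}

\begin{proof}
Arithmetic and harmonic means preserve the upper half-plane. By \eqref{e.means} and induction, $(-1)^k P_k$ and $(-1)^k M_k$ map the upper half-plane to itself, and hence so does $(-1)^k U_k$. Such rational functions have only real simple poles and increase between them.

If $X_j = 0$, then $X_{j+1} = Y_{j+1} = -2$ and all later terms equal $2$. Thus
\begin{equation}\label{e.poles}
|X_k| = 2 \quad \text{at every zero of } \Pi_k .
\end{equation}
In particular $U_k$ has $2^k - 1$ distinct real poles, and it grows linearly at infinity. This gives the first assertion and the existence of a unique center. By \eqref{e.poles}, each band lies in one cell, and each band contains a center.

Since $P_k$ and $M_k$ move in the same direction on a cell, the change in $P_k - M_k = 4/D_k$ is at most the change in $P_k + M_k = 2U_k$ in absolute value. This is \eqref{e.cone}. The center is a simple zero of $X_k$ and splits its cell into two cells of level $k+1$, which proves the last assertion by induction.
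\end{proof}

We regard $\nu_n$ as a probability measure. If $|X_j|$ and $|Y_j|$ both exceed $2$, the same is true at all later steps. So, $\nu_n$-almost surely,
\begin{equation}\label{e.noescape}
\min ( |X_j|, |Y_j| ) \le 2 \qquad \text{for } 0 \le j \le n .
\end{equation}
When working with $\nu_n$, we set $(x_j, y_j) = (X_j, Y_j)$ for $j \le n$ and $x_{j+1} = y_{j+1} = x_j^2 - 2$ for $j \ge n$. Let $\varepsilon_j$ be the sign of $x_j$.

Under $\nu_n$, the cell of level $n$ is uniformly distributed, and $x_{n+j} = 2 \cos (2^j \theta)$ with $\theta$ uniform on $(0,\pi)$ and independent of the cell. Hence \emph{the signs $\varepsilon_0, \varepsilon_1, \dots$ are independent and fair}. For $k \le n$, the first $k$ of them determine the cell of level $k$.

\begin{lemma}\label{l.run}
If $x_k$ and $y_k$ lie within $\eta > 0$ of the same point $\pm 2$, then $\varepsilon_{k+j} = +$ for $1 \le j \le \log_2 \eta^{-1/2}$.
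\end{lemma}

\begin{proof}
Write $2 + \eta = 2 \cosh \vartheta$ with $0 < \vartheta \le \sqrt \eta$. If two numbers lie within $s$ of the same point $\pm 2$, their product lies within $(2+s)^2 - 4$ of $4$. By induction, $x_{k+j}$ and $y_{k+j}$ lie within $2 \cosh (2^j \vartheta) - 2$ of $2$ for $j \ge 1$. This distance is less than $2$ when $2^j \vartheta \le 1$.
\end{proof}

\begin{lemma}\label{l.growth}
Let $n \ge 2$, and let $L$ be the length of the longest run of plus signs that begins at one of the positions $1, \dots, n+1$. Then $\nu_n(L \ge l) \le (n+1) 2^{-l}$ for integers $l \ge 1$, and $\nu_n$-almost surely
$$
\max_{k \le n} |D_k|^{-1} \le C \, 4^L (n + \lambda^{-1}) .
$$
\end{lemma}

\begin{proof}
The first assertion is a union bound. Let $R$ be the maximum in question, and put $w_k = (4 - X_k^2)/D_k^2$. Since $w_{k-1} = (4 - Y_k^2)/D_k^2$, we have $w_k - w_{k-1} = (X_k + Y_k)/D_k$. By \eqref{e.noescape}, $|X_k + Y_k| \le 4 + |D_k|$. Therefore
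$$
w_k \le 4 \lambda^{-2} + n (4R + 1) \qquad (k \le n).
$$
Again by \eqref{e.noescape}, $X_k$ and $Y_k$ lie within $\eta = (2 - |X_k|)_+ + 2 |D_k|$ of the same point $\pm 2$. Lemma~\ref{l.run} gives $\eta > 4^{-L-1}$. So either $|D_k| \ge \eta/4 > 4^{-L-2}$, or $4 - X_k^2 \ge \eta$ and then $D_k^{-2} \le 4^{L+1} w_k$. Thus
$$
R^2 \le 16^{L+2} + 4^{L+1} \big( 4 \lambda^{-2} + n(4R+1) \big),
$$
which implies the claim.
\end{proof}

\subsection{Decay of the Renormalized Coupling}

For $t \ge 1$, define
$$
f_k^\lambda(t) = 2^{-k} \, \# \{ e : X_k(e) = 0, \ |D_k(e)| \ge 1/t \} .
$$
The next proposition is the heart of the paper.

\begin{prop}\label{p.coupling}
For all $\lambda > 0$, $k \ge 2$, and $t \ge 1$, we have $f_k^\lambda(t) \le C t (\log k)/k$.
\end{prop}

We first prove the bound on average. It is essential that the constant is uniform as $\lambda \to \infty$.

\begin{lemma}\label{l.average}
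For $\lambda \ge 1$, $\ell \ge 2$, and $1 \le t \le \ell$,
$$
\sum_{k \le \ell, \ k \text{ even}} f_k^\lambda(t) \le C t \log \ell .
$$
\end{lemma}

\begin{proof}
Let $n = 2 \ell + 2$ and $v = C_0 t$, where $C_0 \ge 2$ will be fixed below. We have
$$
\lambda (U_n - v) = \frac{X_n - v \lambda \Pi_n}{\Pi_n} .
$$
Numerator and denominator are monic. The numerator has one zero in each cell of level $n$, and $\gamma_n$ vanishes at the zeros of the denominator by \eqref{e.poles}. So \eqref{e.thouless} gives
$$
\sum_{U_n(z) = v} \gamma_n(z) = \log \lambda + \int \log |U_n - v| \, d\nu_n .
$$
On the bands of $X_n$ we have $|U_n - v| \le v + 2/|D_n|$. Since the mean of $L$ is $O(\log n)$, Lemma~\ref{l.growth} yields
\begin{equation}\label{e.sumrule}
\sum_{U_n(z) = v} \gamma_n(z) \le \log \lambda + C \log \ell .
\end{equation}
We now estimate individual terms from below. From \eqref{e.trace},
$$
\frac{X_{l+1}}{\Pi_{l+1}} = \frac{X_l}{\Pi_l} + (-1)^l \lambda - \frac{2}{\Pi_{l+1}} .
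$$
Summing, we find for every even $j \le n$ that
\begin{equation}\label{e.series}
U_n = \frac{1}{D_j} \Big[ X_j - 2 \sum_{i=1}^{n-j} \frac{1}{X_j X_{j+1} \cdots X_{j+i-1}} \Big] .
\end{equation}
We also use the following consequence of \eqref{e.trace}. If $X_j$ and $Y_j$ are both at least $2 \cosh \vartheta$, then $X_{j+i}$ and $Y_{j+i}$ are at least $2 \cosh (2^i \vartheta)$. The same holds for upper bounds, provided that $X_j, Y_j \ge 2$.

\textit{Step 1: The rightmost cell.} Here $X_0, \dots, X_{n-1}$ are positive. By \eqref{e.series} with $j = 0$, the solution of $U_n(z) = v$ in this cell satisfies $z \ge v \lambda \ge 2 \lambda$. Hence $\gamma_n(z) \ge \operatorname{arccosh} (z/2) \ge \log \lambda$. This term absorbs the $\log \lambda$ in \eqref{e.sumrule}.

\textit{Step 2: An interval to the left of a center.} Let $k \le \ell$ be even, and let $e$ be a center of level $k$ with $\rho := 1/|D_k(e)| \le t$. Let $e_1 < e$ be the point of the same cell where $U_k = - \rho^2/(100 t^2)$. On $[e_1, e)$ we have $-1/100 \le U_k < 0$, and $1/|D_k|$ differs from $\rho$ by at most $\rho/200$ by \eqref{e.cone}. Put
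$$
\eta = - X_k Y_k = |U_k| (1 - |U_k|) D_k^2 .
$$
Then
$$
0 < \eta \le \frac{1}{99} \quad \text{and} \quad X_k^2 \le \frac{\eta}{99} \quad \text{on } [e_1, e), \qquad \eta(e_1) \ge \frac{1}{103 t^2} .
$$
Since $X_{k+1} = -2 - \eta$ and $Y_{k+1} = -2 + X_k^2$, we obtain, with $j = k+2$,
$$
2 + \eta \le X_j \le 2 + 2\eta, \qquad 2 + 4 \eta \le Y_j \le 2 + 5 \eta, \qquad 2 \eta \le D_j \le 4 \eta .
$$
Define $\vartheta_\pm > 0$ by $2 \cosh \vartheta_- = 2 + \eta$ and $2 \cosh \vartheta_+ = 2 + 5 \eta$. Both are comparable to $\sqrt \eta$, and
$$
2 \cosh (2^i \vartheta_-) \le X_{j+i} \le 2 \cosh (2^i \vartheta_+) \qquad (i \ge 0).
$$
Consequently $[e_1,e)$ lies in the cell of level $n$ whose right endpoint is $e$, and
\begin{equation}\label{e.gammalow}
\gamma_n \ge 2^{-j} \vartheta_- \ge c \, 2^{-k} \sqrt \eta \qquad \text{on } [e_1, e).
\end{equation}

\textit{Step 3: The solution of $U_n = v$ in this interval.} The bracket in \eqref{e.series} is increasing in each of the positive variables $X_{j+i}$. If we substitute $2 \cosh (2^i \vartheta)$ for $X_{j+i}$, it becomes
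$$
2 \cosh \vartheta - 2 \sum_{i=1}^{n-j} \frac{\sinh \vartheta}{\sinh (2^i \vartheta)} = 2 \sinh \vartheta \, \coth (2^{n-j} \vartheta),
$$
because $1/\sinh 2x = \coth x - \coth 2x$. Thus
$$
\frac{c}{\sqrt \eta} \le U_n \le \frac{C}{\sqrt \eta} \coth (2^{n-j} \vartheta_+) \qquad \text{on } [e_1,e).
$$
As $2^{n-j} \ge 2^\ell \ge t$, we have $2^{n-j} \vartheta_+ \ge c$ at $e_1$. Hence $U_n(e_1) \le C_0 t$ for a suitable absolute constant $C_0$, which we now fix. Since $U_n \to \infty$ as $E \uparrow e$, there is $z \in [e_1, e)$ with $U_n(z) = v$. At this point $\sqrt \eta \ge c/v$, so \eqref{e.gammalow} gives $\gamma_n(z) \ge c \, 2^{-k}/t$.

Different centers, of the same or of different levels, are right endpoints of different bounded cells of level $n$. All terms in \eqref{e.sumrule} are nonnegative. Adding the contributions from Steps 1 and 3 proves the lemma.
\end{proof}

\begin{lemma}\label{l.monotone}
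Let $\lambda > 0$ and $k \ge 1$. For all sufficiently large $\lambda_*$, we have $f_k^\lambda(t) \le f_j^{\lambda_*}(t)$ for all $1 \le j \le k$ and $t \ge 1$.
\end{lemma}

\begin{proof}
For $s \in \{+,-\}^j$ and a coupling $\mu > 0$, let $e_s(\mu)$ be the center of the cell with label $s$, and let $\kappa_s(\mu)$ be the value of $|D_j|$ there. The center is a simple zero of $X_j$ at which $X_0, \dots, X_{j-1}$ do not vanish, so it depends smoothly on $\mu$.

The map $(X,Y) \mapsto (XY - 2, X^2 - 2)$ has Jacobian $-2X^2$. Hence $(E, \mu) \mapsto (X_j, D_j)$ has Jacobian $(-2)^j \Pi_j^2$, which is nonzero along the curve $\mu \mapsto (e_s(\mu), \mu)$. Since $X_j$ is constant on this curve, the derivative of $D_j$ along it never vanishes. Moreover, $D_j \neq 0$ on the curve, and $D_j \to 0$ as $\mu \downarrow 0$ because $e_s(\mu)$ stays bounded. It follows that $\kappa_s$ is increasing.

Now return to the coupling $\lambda$ and fix a cell $I$ of level $i = k - j$. Let $e \in I$ be a center of level $k$. If $D_i > 0$ on $I$, then $(X_i(e), Y_i(e))$ is an initial condition for \eqref{e.trace} with coupling $\mu = D_i(e)$, and $j$ further steps lead to $X = 0$. Therefore
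$$
|D_k(e)| = \kappa_s(|D_i(e)|),
$$
where $s$ lists the signs of $X_i(e), \dots, X_{k-1}(e)$. If $D_i < 0$ on $I$, the same holds with the first sign reversed, since $(X,Y)$ and $(-X,-Y)$ have the same image under the trace map.

In both cases $e \mapsto s$ is a bijection from the level $k$ centers in $I$ onto $\{+,-\}^j$. If $\lambda_*$ exceeds all the finitely many numbers $|D_i(e)|$, then $|D_k(e)| \le \kappa_s(\lambda_*)$. Summing over $I$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.coupling}]
We may assume that $t \le k$. Choose $\lambda_* \ge 1$ as in Lemma~\ref{l.monotone}. Average the inequality of that lemma over the even $j \in [2,k]$, and apply Lemma~\ref{l.average} with coupling $\lambda_*$ and $\ell = k$.
\end{proof}

\subsection{Distance From the Band Edges}\label{ss.edges}

To compare $F_k$ with $F_{k-1}$, we need $D_k$ to be small relative to the distance from $X_k$ to $\pm 2$. Put
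$$
m_k = \min (|P_k|, |M_k|) = \frac{\big| |X_k| - 2 \big|}{|D_k|} .
$$
If $m_k \ge 2$ and $\min(|X_k|, |Y_k|) \le 2$, then
\begin{equation}\label{e.inside}
|X_k| \le 2 - 2 |D_k| \quad \text{and} \quad |Y_k| < 2 .
\end{equation}
In particular, $P_k$ and $M_k$ then have opposite signs.

\begin{lemma}\label{l.smallU}
For $2 \le k \le n$ and $t \ge 1$, we have $\nu_n (|U_k| \le t) \le C t (\log k)^2/k$.
\end{lemma}

\begin{proof}
Condition on a cell of level $k$, and let $\kappa$ be the value of $|D_k|$ at its center. Suppose that $t \kappa \le 1$ and $|U_k(E)| \le t$. By \eqref{e.cone}, $|D_k(E)| \le 2 \kappa$. Hence $|X_k| \le 2 t \kappa$ and $|Y_k| \le 4 t \kappa$, so that $x_{k+1}$ and $y_{k+1}$ lie within $(3 t \kappa)^2$ of $-2$. Lemma~\ref{l.run} forces $\varepsilon_{k+1+j} = +$ for $1 \le j \le \log_2 (1/(3t\kappa))$.

The conditional probability of $|U_k| \le t$ is therefore at most $6 \min(1, t\kappa)$, whatever the value of $\kappa$. By Proposition~\ref{p.coupling}, the average of $\min(1,t\kappa)$ over the cells is
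$$
\int_0^1 f_k^\lambda(t/s) \, ds \le \int_0^1 \min \Big( 1, \frac{C t \log k}{k s} \Big) \, ds \le \frac{C t (\log k)^2}{k} . \qedhere
$$
\end{proof}

\begin{lemma}\label{l.edges}
For $2 \le k \le n+1$,
$$
\int \min (1, 2/m_k) \, d\nu_n \le C (\log k)^4/k .
$$
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Integrating as in the previous proof, we see that it suffices to show
\begin{equation}\label{e.mtail}
\nu_n (m_k \le t) \le C t (\log k)^3/k \qquad \text{for } 2 \le t \le k .
\end{equation}
Let $l = \lceil \log_{3/2} k \rceil$. By Lemma~\ref{l.smallU}, outside a set of measure $C t (\log k)^3/k$ we have
$$
|U_j| \ge t + 26 \qquad \text{for } k - 3l \le j < k .
$$
Assume this, and distinguish two cases.

\textit{Case 1: $m_j \ge 2$ for some $j \in [k-3l, k-l]$.} By \eqref{e.noescape} and \eqref{e.inside}, $P_j$ and $M_j$ have opposite signs. So \eqref{e.means} gives $|P_{j+1}| \ge t+1$ and $|M_{j+1}| \ge 2 m_j - 1 \ge \frac32 m_j$. In particular $m_{j+1} \ge 2$, and we can iterate. We arrive at $m_k \ge \min (t+1, 2 (3/2)^l) > t$.

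\textit{Case 2: $m_j < 2$ for all $j \in [k-3l, k-l]$.} For these $j$ we have $26 |D_j| \le |X_j| < 2 + 2|D_j|$, so $|D_j| \le 1/12$. Then $X_j$ and $Y_j$ lie within $1/4$ of the same point $\pm 2$, and $\varepsilon_{j+1} = +$ by Lemma~\ref{l.run}. This case has probability at most $2^{-2l} \le 1/k$.

This proves \eqref{e.mtail}.
\end{proof}

\subsection{Bounds on the Spectral Densities}

From now on, constants may depend on $\lambda$. Suppose that $k \ge 1$, $m_k \ge 2$, and \eqref{e.inside} holds. We have
$$
\alpha_k^2 + \beta_k^2 + \alpha_k \beta_k X_k \ge |\alpha_k \beta_k| (2 - |X_k|) = |\alpha_k \beta_k| \, m_k |D_k| .
$$
Replacing $X_k$ by $Y_k$ therefore changes the numerator in \eqref{e.density} by a factor in $[1 - 1/m_k, 1 + 1/m_k]$. The same is true of $2 + X_k$ and of $2 - X_k$. Thus, for every $r$,
\begin{equation}\label{e.ratio}
e^{-3/m_k} \le F_k / F_{k-1} \le e^{3/m_k} .
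\end{equation}

At the remaining levels we need a crude bound, and for this we must control the large values of $D_k$.

\begin{lemma}\label{l.large}
Let $\Lambda = \max_{k \le n} \big| \log |D_k| \big|$. There is $\delta_1 > 0$ such that $\nu_n (\Lambda > n^{1/8}) \le C n^{-\delta_1}$ for all $n \ge 2$.
\end{lemma}

\begin{proof}
Lemma~\ref{l.growth} takes care of the small values of $|D_k|$. For the large values, we first show the following. If $1 \le j \le n-4$ and $|D_i| > 40$ for $j < i \le j+4$, then
\begin{equation}\label{e.pattern}
(\varepsilon_j, \varepsilon_{j+1}, \varepsilon_{j+3}, \varepsilon_{j+4}) \neq (+,-,+,-) .
\end{equation}
Indeed, let $j \le i \le j+3$. If $|X_i| \le 2$, then $|Y_{i+1}| \le 2$ and so $|X_{i+1}| > 38$. If $|X_i| > 2$, then $|Y_{i+1}| > 2$ and so $|X_{i+1}| \le 2$ by \eqref{e.noescape}. The two situations alternate, and the first occurs for $i = j$ or for $i = j+3$. If \eqref{e.pattern} failed, for this $i$ we would have $0 < X_i \le 2$ and $X_{i+1} < -38$. But $Y_i \ge -2$ gives $X_{i+1} \ge -6$, a contradiction.

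By \eqref{e.noescape}, $|X_i| \le 2 + |D_i|$, and hence $1 + |D_{i+1}| \le (1 + |D_i|)^2$. Put $A = \log (1 + \max(40, \lambda))$, and suppose that $\log (1 + |D_k|) > x > A$ for some $k \le n$. Let $i$ be the last index before $k$ with $|D_i| \le 40$, or $i = 0$ if there is none. Then $2^{k-i} A > x$. So $k - i \ge 5q$, where $q = \lfloor \frac15 \log_2 (x/A) \rfloor$, and \eqref{e.pattern} holds for $j = i+1, i+6, \dots, i + 5q - 4$.

Furthermore, let $e$ be the center of the cell of level $i+1$ that contains $E$. By \eqref{e.cone},
$$
\frac{1}{|D_{i+1}(e)|} \le \frac{1 + |X_{i+1}(E)|/2}{|D_{i+1}(E)|} \le \frac{2}{40} + \frac12 < 1 .
$$
The event $|D_{i+1}(e)| \ge 1$ has probability $f_{i+1}^\lambda(1)$ and depends only on $\varepsilon_0, \dots, \varepsilon_i$. By independence and Proposition~\ref{p.coupling},
$$
\nu_n \Big( \max_{k \le n} \log (1 + |D_k|) > x \Big) \le \sum_{i < n} f_{i+1}^\lambda(1) \Big( \frac{15}{16} \Big)^q \le C (\log n)^2 x^{-c} .
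$$
Now take $x = n^{1/8}$.
\end{proof}

\begin{lemma}\label{l.bounded}
There are $\delta_2 > 0$ and Borel sets $\mathcal{B}_n$, independent of $r$, such that $\nu_n(\mathcal{B}_n) \le C n^{-\delta_2}$ and $F_n \le \exp (C n^{1/4})$ almost everywhere outside $\mathcal{B}_n$.
\end{lemma}

\begin{proof}
Consider $E$ in a band of $X_n$. Call $k \le n$ regular if $m_k \ge 2$, and set
$$
B = \sum_{k=0}^n \min (1, 2/m_k) .
$$
At most $B$ levels are irregular. For regular $k$, \eqref{e.inside} gives $2 - |X_k| \ge 2 e^{-\Lambda}$, so by \eqref{e.density}
$$
c \, e^{-\Lambda} Q_k \le F_k \le C e^{\Lambda} Q_k .
$$
For all $k < n$ we have $|X_k|^{\pm 1} = |D_{k+1}/D_k|^{\pm 1} \le e^{2\Lambda}$. Hence $Q_{k+1} \le 9 e^{2 \Lambda} Q_k$ by \eqref{e.Q}.

Let $G_k = F_k$ for regular $k$ and $G_k = Q_k$ otherwise. Then $G_0 \le C e^\Lambda$. If $k-1$ and $k$ are both regular, \eqref{e.ratio} gives $G_k \le e^{3/m_k} G_{k-1}$. In the at most $2B$ other steps, $G_k \le C e^{4 \Lambda} G_{k-1}$. So, if $n$ is regular,
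$$
F_n \le \exp \big( C (1 + \Lambda)(1 + B) \big) .
$$
Let $\mathcal{B}_n$ be the set where $m_n < 2$, or $\Lambda > n^{1/8}$, or $B > n^{1/8}$. Lemma~\ref{l.edges} gives $\nu_n(m_n < 2) \le C (\log n)^4/n$ and $\int B \, d\nu_n \le C (\log n)^5$. Markov's inequality and Lemma~\ref{l.large} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.approx}]
Wherever $F_k$ or $F_{k-1}$ is nonzero, $\min(|X_k|, |Y_k|) \le 2$. Thus \eqref{e.ratio} implies that almost everywhere
$$
|F_k - F_{k-1}| \le C \min (1, 2/m_k) (F_k + F_{k-1}) .
$$
The function $m_k$ does not depend on $r$. Averaging over $r$ and applying Lemma~\ref{l.edges} with $n = k$ and $n = k-1$, we obtain \eqref{e.tv}.

For \eqref{e.osc}, let $k$ be large, $n = k - \lceil \sqrt k \rceil$, and $h = k^3 2^{-k}$. Let $K = \exp (C n^{1/4})$ be the bound from Lemma~\ref{l.bounded}. By the second expression in \eqref{e.floquet}, for each $s > 0$ the set $\{ F_n > s \}$ is a union of at most $C 2^n$ intervals. Integrating over $s \in (0,K)$ gives $\osc (\min(F_n, K), h) \le C 2^n K h$. Therefore
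$$
\osc (F_k, h) \le C 2^n K h + 2 \int_{\mathcal{B}_n} F_n \, dE + 2 \sum_{j = n+1}^k \| F_j - F_{j-1} \|_1 .
$$
The first term is at most $C k^3 2^{-\sqrt k} \exp (C k^{1/4})$. The second has mean $2 \nu_n(\mathcal{B}_n) \le C k^{-\delta_2}$. The third has mean at most $C (\log k)^4 k^{-1/2}$ by \eqref{e.tv}. This proves \eqref{e.osc}.
\end{proof}

\section{Absolutely Continuous Spectrum in the Plane}\label{s.plane}

We return to arbitrary $a \neq b$. Two consecutive approximants usually agree on a long interval around the origin, so $F_k - F_{k-1}$ has many vanishing moments. In a convolution, this lets us use the oscillation of the other factor.

\begin{lemma}\label{l.conv}
Let $h_k = k^{5/2} 2^{-k}$. For all large $k$ and every probability density $G$,
$$
\EE \, \| (F_k - F_{k-1}) * G \|_1 \le C \, \frac{(\log k)^4}{k} \, \osc (G, h_k) + \frac{C}{k^2} .
$$
\end{lemma}

\begin{proof}
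Put $g = F_k - F_{k-1}$ and $d = \operatorname{dist}(0, \Gamma_k)$. We have $\|g\|_1 \le 2$, and $g$ is supported in a fixed interval $[-R,R]$. The event $d < 2^k/k^2$ has probability at most $C/k^2$, so we may assume that $d \ge 2^k/k^2$.

The potentials $V_{r,k}$ and $V_{r,k-1}$ differ only on $\Gamma_k$. Hence the moments of $g$ of order less than $d$ vanish. For $|\xi| \le 1/h_k \le d/\sqrt k$ and large $k$, Taylor's formula gives
$$
|\hat g(\xi)| \le \frac{2 (R |\xi|)^d}{d!} \le 2 \Big( \frac{eR}{\sqrt k} \Big)^d \le 2 e^{-d} .
$$
Fix a nonnegative Schwartz function $\chi$ of integral one whose Fourier transform is supported in $[-1,1]$. Let $\chi_k(x) = h_k^{-1} \chi(x/h_k)$. Then $\| g * \chi_k \|_\infty \le C h_k^{-1} e^{-d}$. The integral of $|g * \chi_k|$ outside $[-R-1, R+1]$ is at most $2 \int_{|x| > 1} \chi_k \le C h_k$. Together these give
$$
\| g * \chi_k \|_1 \le C/k^2 .
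$$
On the other hand,
$$
\| G - G * \chi_k \|_1 \le \osc (G, h_k) \int (1 + |x|) \chi(x) \, dx \le C \osc (G, h_k) .
$$
Now write $g * G = g * (G - G * \chi_k) + (g * \chi_k) * G$ and use \eqref{e.tv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $F_k$ and $\tilde F_k$ be the densities associated with the two subshifts, with independent phases $r$ and $\tilde r$. We have
$$
F_k * \tilde F_k - F_{k-1} * \tilde F_{k-1} = (F_k - F_{k-1}) * \tilde F_k + F_{k-1} * (\tilde F_k - \tilde F_{k-1}) .
$$
Apply Lemma~\ref{l.conv} to the first term with $\tilde r$ fixed and to the second with $r$ fixed. Then average over the remaining phase, using \eqref{e.osc}. This shows that for some $\delta > 0$ and all large $k$,
$$
\EE \, \| F_k * \tilde F_k - F_{k-1} * \tilde F_{k-1} \|_1 \le C \, \frac{(\log k)^4}{k^{1 + \delta}} + \frac{C}{k^2} .
$$
The right-hand side is summable. Hence $F_k * \tilde F_k$ converges in $L^1(\R)$ for almost every $(r, \tilde r)$.

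If $r, \tilde r \notin \Z$, the approximants converge pointwise to $V_r$ and $\tilde V_{\tilde r}$. The measures $(F_k * \tilde F_k) \, dE$ then converge weakly to the spectral measure of $H_{V_r, \tilde V_{\tilde r}}$ at $\delta_{(0,0)}$. This spectral measure is therefore almost surely absolutely continuous. By translation invariance, almost surely the same holds for all $\delta_j$, $j \in \Z^2$. These vectors span a dense subspace of $\ell^2(\Z^2)$, so the spectrum is purely absolutely continuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
The density of states measure is the average of the spectral measures at $\delta_{(0,0)}$, and its support is the spectrum. This gives (a). In dimension $d$, the spectral measure of each $\delta_j$ is the convolution of a spectral measure of $H_{V_1,V_2}$ with a probability measure. This gives (b).
\end{proof}

\end{document}
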